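\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\Oc}{\mathbb O}
\newcommand{\PP}{\mathbf P}
\newcommand{\Sph}{\mathbf S}
\newcommand{\cO}{\mathfrak o}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\tO}{\mathrm{O}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\PGO}{\mathrm{PGO}}
\newcommand{\PGSO}{\mathrm{PGSO}}
\newcommand{\STh}{S\Theta}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
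\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[A character identity for $G_2$]{The Local Langlands Correspondence for $G_2$: a character identity with $\GL_7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We express the stable character of every tempered $L$-packet of $p$-adic $G_2$ as an integral over the octonions of norm one. The integrand is the stable character of $\Sp_6$, or equivalently the twisted character of $\GL_7$, with the same parameter. This transform kills the parameters that do not factor through $G_2(\C)$, and it has an explicit inverse on those that do. It gives the stable transfer for the non-endoscopic embedding $G_2(\C)\subset\SO_7(\C)$, and it characterizes the Local Langlands Correspondence for $G_2$ by character identities, for every $p$.
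\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$, with $p$ arbitrary. This article gives a formula for the stable character of every tempered $L$-packet of $G_2(F)$, and deduces a characterization of the packets.

The Local Langlands Correspondence for $G_2$ was constructed by Gan and Savin \cite{GS} through exceptional theta correspondences, and explicitly for $p\ne2,3$ by Aubert and Xu \cite{AX}. Suzuki and Xu \cite{SX} computed the characters in certain depth-zero mixed packets and used stability to identify their members. Takanashi \cite{Ta2} has since proved that all tempered Gan--Savin packets are stable and satisfy the endoscopic character identities. Those identities express the unstable combinations of characters in a packet through characters of $\GL_2$ and $\GL_3$, but they give no formula for the stable combination. For a classical group the stable character is a twisted character of a general linear group, and this is how the correspondence is defined. The group $G_2$ is not a twisted endoscopic group of $\GL_7$. Accordingly, \cite{Ta2} compares it with $\PGSO_8$, whose relevant packets are singled out with the help of theta correspondences.

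We show that there is nevertheless a character identity between $G_2$ and $\GL_7$. Let $\varphi$ be a tempered parameter for $G_2$, and let $\varphi_7$ be its composite with the $7$-dimensional representation. Let $\STh_{\varphi_7}$ be the stable character of $\Sp_6(F)$ with parameter $\varphi_7$, which is a twisted character of $\GL_7(F)$. We prove (Theorem~\ref{main}) that
\[
\boxed{\ \STh_\varphi(\cN g)=\frac1{n_\varphi}\lim_{s\to0}\ \gamma(s,\varphi_7)\int_{N(x)=1}\STh_{\varphi_7}\big(y\mapsto\overline{g_1(y)\,x}\big)\,\|x\|^{-2s}\,dx\ }
\]
as distributions in $g=(g_1,g_2,g_3)\in\Spin_8(F)$. Here $x$ runs over the split octonions of norm one. The isometry $y\mapsto\overline{g_1(y)x}$ has determinant $-1$, so its eigenvalues define a stable class in $\Sp_6$. The map $\cN$ reaches every strongly regular stable class of $G_2$, and $n_\varphi$ is the number of distinct characters $\chi$ with $\chi^2=1$ that occur in $\varphi_7\oplus\one$. For a parameter of $\Sp_6$ that does not factor through $G_2(\C)$, the limit is zero. We also invert the formula (Theorem~\ref{inverse}). As a consequence, every irreducible tempered character of $G_2(F)$ is expressed through characters of $\GL_2$ and $\GL_3$ and twisted characters of $\GL_7$ (Corollary~\ref{characterization}).

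The proof uses the fact that a $3$-cycle is a product of two transpositions. Stable characters of $\Sp_6$ are twisted characters of $\SO_8$ for an outer automorphism of order $2$. By \cite{Ta2}, stable characters of $G_2$ are twisted characters for an outer automorphism of order $3$. We pass from one to the other by convolving with the reflections of a half-spin representation, and these act on the vector representation by octonion multiplication. The convolution usually diverges. In \S\ref{reflections} we regularize it and evaluate it with an intertwining operator for $\tO_{10}$. In \S\ref{formulas} we combine this with Clifford theory.

Langlands \cite{La} asked for the operators that relate the stable characters of two groups along a homomorphism of $L$-groups. The model is the Gelfand--Graev formula for $\SL_2$ \cite{GGPS}; see also \cite{JL}. Theorems~\ref{main} and~\ref{inverse} give such operators for $G_2(\C)\subset\SO_7(\C)$, normalized by the standard $\gamma$-factor. Two ideas in the proof come from earlier work. The link between residues of intertwining operators and integrals over twisted classes, such as the reflections, is due to Shahidi \cite{Sh}; it was applied to formal degrees in \cite{HII}. The use of triality to move between $\Sp_6$ and $G_2$ follows Chenevier--Gan \cite{CG} and Gan--Savin \cite{GS}.

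We treat only tempered parameters, and we use the theorems of Arthur \cite{Art} and Takanashi \cite{Ta1,Ta2} without reproving them. Those theorems rely on the stabilized twisted trace formula, hence on the twisted weighted fundamental lemma. The introduction of \cite{Ta2} describes Halleck-Dub\'e's recent work on the latter.

\section{Preliminaries}

Let $\cO$ be the ring of integers of $F$ and $q$ the size of its residue field. We denote a split group and its group of $F$-points by the same symbol. Fix a nontrivial additive character $\psi$ of $F$. Let $dt$ be the self-dual measure on $F$, let $d^\times t=dt/|t|$, and write $\gamma(s,\cdot)$ for $\gamma(s,\cdot,\psi)$. The trivial representation of $WD_F=W_F\times\SL_2(\C)$ is denoted $\one$. The character of a representation $\pi$ of finite length is denoted $\Theta_\pi$. It is a locally integrable function, also for disconnected groups \cite{Cl}.

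\subsection{Stable characters}

Let $\varphi\colon WD_F\to G_2(\C)$ be a tempered parameter, with component group $S_\varphi$. The representation $\varphi_7$ determines $\varphi$ up to conjugacy \cite[Lemma~2.4]{GS}. The members $\pi(\varphi,\rho)$ of its $L$-packet are indexed by the irreducible representations $\rho$ of $S_\varphi$ \cite{GS,Ta2}. We put
\[
\STh_\varphi=\sum_\rho\dim(\rho)\,\Theta_{\pi(\varphi,\rho)}.
\]

Let $\xi\colon WD_F\to\SO_7(\C)$ be a tempered parameter for $\Sp_6$. Let $\STh_\xi$ be the sum of the characters in its packet. It is stable, so we view it as a function of the characteristic polynomial. By \cite[Theorem~2.2.1]{Art}, its pullback under the norm map is the twisted character of the self-dual representation of $\GL_7$ with parameter $\xi$.

\subsection{Octonions and triality}\label{triality}

Let $\Oc$ be the split octonion algebra, with norm $N$, trace $\Tr$ and bilinear form $\langle x,y\rangle=\Tr(x\bar y)$. Let $\tO_8=\tO(\Oc,N)$, and let $\tO_8^-$ be the set of elements of determinant $-1$. For $N(x)\neq0$, let $r_x\in\tO_8^-$ be the reflection in $x$.

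Let $V_1,V_2,V_3$ be three copies of $\Oc$, with the cyclically symmetric trilinear form $\Tr(y_1y_2y_3)$. We recall the principle of triality \cite[\S35]{KMRT}. The group $\Spin_8$ consists of the triples $g=(g_1,g_2,g_3)\in\SO_8^3$ that preserve the trilinear form. More generally, consider the linear automorphisms of $V_1\oplus V_2\oplus V_3$ that permute the summands by similitudes and multiply the trilinear form by a scalar. Modulo $(F^\times)^3$ they form the group
\[
D^+=D\rtimes\mathfrak S_3,\qquad D=\PGSO_8.
\]
Let $D_i\subset D^+$ be the stabilizer of $V_i$. Restriction to $V_i$ identifies $D_i$ with $\PGO(V_i)$, and $D$ with $\PGSO(V_i)$.

Let $\tO_{(i)}\subset D_i$ and $\SO_{(i)}\subset D$ be the images of $\tO(V_i)=\tO_8$ and $\SO(V_i)=\SO_8$. They are the kernels of the similitude character with values in $F^\times/F^{\times2}$. Both are normal subgroups of index
\begin{equation}\label{index}
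m=[F^\times:F^{\times2}]=4/|2|.
\end{equation}
Let $\theta(y_1,y_2,y_3)=(y_3,y_1,y_2)$. Conjugation by $\theta$ permutes the three groups $\tO_{(i)}$, and it respects their identifications with $\tO_8/\{\pm1\}$.

\begin{lemma}\label{sigma}
For $N(x)\ne0$, the formula
\[
\sigma_x(y_1,y_2,y_3)=\big(\overline{y_2x},\ \overline{xy_1},\ x\bar y_3x\big)
\]
defines an element of $D^+$, namely the class of $r_x$ in $\tO_{(3)}$. For $g\in\Spin_8$, the element $\sigma_x\theta g$ lies in $D_1\smallsetminus D$. It acts on $V_1$ by
\[
A_{g,x}\colon y\mapsto\overline{g_1(y)\,x},
\]
which is a similitude with multiplier $N(x)$.
\end{lemma}

\begin{proof}
The Moufang identity gives $(xy_1)(y_2x)=x(y_1y_2)x$. Hence the value of the trilinear form at $\sigma_x(y_1,y_2,y_3)$ is
\[
\langle x(y_1y_2)x,\ x\bar y_3x\rangle=N(x)^2\langle y_1y_2,\bar y_3\rangle=N(x)^2\Tr(y_1y_2y_3).
\]
Thus $\sigma_x\in D_3$. On $V_3$ we have $x\bar yx=\langle x,y\rangle x-N(x)y=-N(x)r_x(y)$. Finally, $\theta g$ maps $V_1$ to $V_2$ by $g_1$, and $\sigma_x$ maps $V_2$ back to $V_1$. The product exchanges $V_2$ and $V_3$.
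\end{proof}

The group $G_2$ is the principal twisted endoscopic group of $D\theta$. We write $\cN\delta$ for the norm of $\delta\in D\theta$, which is a stable class in $G_2$. For $g\in\Spin_8$ we abbreviate $\cN(\theta g)$ to $\cN g$. Appendix~\ref{norms} gives formulas for $\cN g$. It also explains why the two transfer identities quoted below can be written as identities of functions.

\subsection{Twisted characters of $\tO_8$}

An irreducible tempered representation of $\SO_8$ has an $8$-dimensional orthogonal parameter, which is unchanged under conjugation by similitudes.

The characteristic polynomial of $A\in\tO_8^-$ has the form $(T^2-1)P_A(T)$, with $P_A$ reciprocal of degree $6$. We put $\STh_\xi(A)=\STh_\xi(P_A)$.

\begin{theorem}[Arthur {\cite[Theorem~2.2.4]{Art}}]\label{arthur-twisted}
Let $\xi$ be a tempered parameter for $\Sp_6$. Each member $\tau$ of the packet $\Pi_{\xi\oplus\one}$ of $\SO_8$ has an extension $\tau^+$ to $\tO_8$ such that
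\[
\sum_{\tau\in\Pi_{\xi\oplus\one}}\Theta_{\tau^+}(A)=\STh_\xi(A)\qquad\text{for strongly regular }A\in\tO_8^-.
\]
\end{theorem}

In the parametrization of \cite{AG}, $\tau^+$ is the extension whose enhancement is trivial on the reflection in the summand $\one$.

\subsection{Packets of $\PGSO_8$}

Let $\Pi$ be an irreducible tempered representation of $D$. The constituents of $\Pi|_{\SO_{(i)}}$ have a common parameter, which we call $\phi_i(\Pi)$.

\begin{theorem}[Takanashi]\label{takanashi}
To each tempered parameter $\varphi$ for $G_2$ is attached a packet $\Pi^\sharp_\varphi$ of $D$, in the sense of Xu \cite{Xu2}, with the following properties.
\begin{enumerate}
\item Every $\Pi\in\Pi_\varphi^\sharp$ is invariant under $D^+$, and $\phi_i(\Pi)=\varphi_7\oplus\one$ for all $i$.
\item If $\Pi$ is irreducible and tempered, and $\one$ occurs in both $\phi_1(\Pi)$ and $\phi_3(\Pi)$, then $\Pi$ lies in some $\Pi^\sharp_\varphi$.
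\item The function $\STh_\varphi$ is stable. If $\widetilde\Pi$ denotes an extension of $\Pi$ to $D^+$, then
\[
\sum_{\Pi\in\Pi^\sharp_\varphi}\Theta_{\widetilde\Pi}(\delta)=\STh_\varphi(\cN\delta)\qquad\text{for strongly regular }\delta\in D\theta.
\]
\end{enumerate}
\end{theorem}

Parts (1) and (2) come from \cite[Propositions~3.58 and~6.6]{Ta1} and are recalled in \cite[\S\S2--5]{Ta2}. Part (3) is contained in the first main theorem of \cite{Ta2}. Since $H^2(\mathfrak S_3,\C^\times)=0$, each $\Pi\in\Pi^\sharp_\varphi$ has exactly two extensions to $D^+$. They differ by the sign character, so they agree on $D\theta$, and they restrict to the two extensions of $\Pi$ to $D_1$.

\begin{definition}
Let $n_\varphi$ be the number of distinct characters $\chi$ with $\chi^2=1$, including the trivial one, that occur in $\varphi_7\oplus\one$.
\end{definition}

\begin{lemma}\label{xu}
The restriction of $\bigoplus_{\Pi\in\Pi_\varphi^\sharp}\Pi$ to $\SO_{(1)}$ is the sum of the members of $\Pi_{\varphi_7\oplus\one}$, each taken once. Each $\Pi$ contributes exactly $n_\varphi$ of them.
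\end{lemma}

\begin{proof}
View $\varphi$ as a parameter with values in $\Spin_8(\C)$. For $\chi^2=1$, let $\varphi^\chi$ be its twist by $\chi$, where $\chi$ takes values in the kernel of the first $8$-dimensional representation. By \cite[\S6]{Xu1} and \cite[Theorem~4.6]{Xu2}, the first assertion holds, and the length of $\Pi|_{\SO_{(1)}}$ is the number of $\chi$ for which $\varphi^\chi$ is conjugate to $\varphi$.

The first $8$-dimensional representation of $\varphi^\chi$ is $\varphi_7\oplus\one$, and the other two are $(\varphi_7\oplus\one)\otimes\chi$. So if $\varphi^\chi$ is conjugate to $\varphi$, then $\chi$ occurs in $\varphi_7\oplus\one$. Conversely, suppose that $\chi$ occurs. Then $\varphi^\chi$ fixes an anisotropic vector in each of two of the three representations, so it can be conjugated into $G_2(\C)$. The resulting parameter has $7$-dimensional representation $\varphi_7$, and is therefore conjugate to $\varphi$.
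\end{proof}

\section{Averaging over reflections}\label{reflections}

\subsection{Measures}

Fix a maximal order $\Lambda\subset\Oc$. It is a self-dual lattice on which $N$ is integral. Put $\|x\|=\min\{|t|:x\in t\Lambda\}$. Give $\Oc$ the measure $dx$ that is self-dual for $\psi(\langle x,y\rangle)$. Give the quadric
\[
\Sph=\{x\in\Oc:N(x)=1\}
\]
the quotient measure $dx/dN$, which we also write as $dx$.

Let $\PP$ be the set of anisotropic lines $[x]$ in $\Oc$. Define a measure $d[x]$ and a height function $h\geq1$ on $\PP$ by
\[
|N(x)|^{-4}\,dx=d^\times t\ d[x],\qquad h([x])=\|x\|^2/|N(x)|.
\]

\begin{lemma}\label{measure}
Let $k$ be an integrable function on $\PP$, supported on the lines on which $N$ takes square values. Then
\[
\int_\PP k\ d[x]=\frac{|2|}2\int_\Sph k([y])\,dy.
\]
\end{lemma}

\begin{proof}
The map $(t,y)\mapsto x=ty$ from $F^\times\times\Sph$ to the union of these lines is two-to-one. Since $N(x)=t^2$, we have $dx=|t|^6dy\cdot|2t|\,dt$. Thus $|N(x)|^{-4}dx=|2|\,d^\times t\,dy$.
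\end{proof}

For the rest of this section, $U$ is a representation of $\tO_8$ whose restriction to $\SO_8$ is a finite sum of irreducible tempered representations, all with the same parameter $\phi$. We study the operator
\begin{equation}\label{R}
R_U(s)=\int_\PP h([x])^{-s}\,U(r_x)\,d[x].
\end{equation}
Convergence of such an integral means absolute convergence for each matrix coefficient. The function $h$ is invariant under the stabilizer of $\Lambda$, and $U$ is admissible. So, when it converges, $R_U(s)$ is an endomorphism of the vector space $U$.

\subsection{Calculating an intertwining operator for $\tO_{10}$}

Let $\tO_{10}$ be the orthogonal group of $Fe\oplus\Oc\oplus Fe'$, with the quadratic form $ae+y+be'\mapsto ab+N(y)$. Let $P$ be the stabilizer of $Fe$. Its Levi subgroup is $\GL_1\times\tO_8$, and its modulus character is $(a,A)\mapsto|a|^8$. Its unipotent radical consists of the elements
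\[
n(x)\colon\quad e\mapsto e,\qquad y\mapsto y-\langle x,y\rangle e,\qquad e'\mapsto e'+x-N(x)e\qquad(x\in\Oc).
\]
Let $w$ exchange $e$ and $e'$ and fix $\Oc$, and put $\bar n(x)=wn(x)w$. Let $I(s)=\Ind_P^{\tO_{10}}(|\cdot|^s\boxtimes U)$, with normalized induction. The standard intertwining operator $M(s)\colon I(s)\to I(-s)$ is
\[
M(s)\Phi(g)=\int_\Oc\Phi(wn(x)g)\,dx.
\]
It converges for $\operatorname{Re}s>0$ and is rational in $q^{-s}$ \cite[\S IV]{Wa}.

\begin{theorem}[Arthur]\label{arthur-lir}
The operator $\gamma(s,\phi)M(s)$ is holomorphic at $s=0$. Suppose that $\phi=\xi\oplus\one$ and $U=\tau^+$ as in Theorem~\ref{arthur-twisted}, with $\tau(-1)=1$. Then its value at $s=0$ is the identity.
\end{theorem}

The first assertion is \cite[Proposition~2.3.1]{Art}. The second is a case of the local intertwining relation \cite[Theorem~2.4.1]{Art}; see also \cite{AGIKMS}, and \cite{AG} for the formulation in terms of full orthogonal groups.

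To compare conventions, let $r_0$ be the reflection that induces the pinned automorphism of $\SO_8$. After restriction to $\SO_{10}$, our $M(s)$ is the standard operator for the representative $wr_0$, composed with $\tau^+(r_0)$. Arthur's representative differs from $wr_0$ by a central element of the Levi subgroup, and this element acts trivially at $s=0$. The Weyl element comes from the identity component of the centralizer of $\xi\oplus\one\oplus\one\oplus\one$, and it acts on $\xi\oplus\one$ by the reflection in $\one$. The scalar in the intertwining relation is thus the value of the enhancement of $\tau^+$ on this reflection, which is $1$.

For $v\in U$, let $\Phi_{s,v}\in I(s)$ be the section supported on $P\bar n(\Lambda)$ with $\Phi_{s,v}(\bar n(z))=v$ for all $z\in\Lambda$.

\begin{lemma}\label{M-R}
The integral \eqref{R} converges for $\operatorname{Re}s>0$, is rational in $q^{-s}$, and satisfies
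\[
M(s)\Phi_{s,v}(1)=\frac{\vol(\cO^\times,d^\times t)}{1-q^{-2s}}\,R_U(s)v.
\]
\end{lemma}

\begin{proof}
Suppose $N(x)\ne0$, and put $z=x/N(x)$. Then $N(z)=N(x)^{-1}$ and $\langle x,z\rangle=2$, so
\[
n(x)\bar n(z)e=n(x)\big(e+z-N(z)e'\big)=-N(x)^{-1}e'.
\]
Hence $wn(x)\bar n(z)$ lies in $P$, with $\GL_1$-component $-N(x)^{-1}$. Its $\tO_8$-component fixes $x^\perp$ and has determinant $-1$, so it equals $r_x=r_z$. It follows that
\[
\Phi_{s,v}(wn(x))=|N(x)|^{-s-4}\,1_\Lambda(z)\,U(r_z)v.
\]
The inversion $x\mapsto z$ has Jacobian $|N(x)|^{-8}$, so it preserves the measure $|N(x)|^{-4}dx$. Therefore
\[
M(s)\Phi_{s,v}(1)=\int_\Lambda|N(z)|^{s}\,U(r_z)v\ |N(z)|^{-4}dz.
\]
Write $z=tz_0$ with $\|z_0\|=1$ and $t\in\cO$. Then $|N(z)|^s=|t|^{2s}h([z])^{-s}$, and integrating over $t$ gives the formula. The same computation with absolute values of matrix coefficients shows that \eqref{R} converges wherever $M(s)$ does.
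\end{proof}

\subsection{The operator $R_U(s)$ near $s=0$}

For a tempered parameter $\phi$, the factor $\gamma(s,\phi)$ is holomorphic at $s=0$. It vanishes there if and only if $\one$ occurs in $\phi$.

\begin{proposition}\label{limit}
The following limits hold on each vector of $U$.
\begin{enumerate}
\item If $\one$ does not occur in $\phi$, then $\lim_{s\to0}R_U(s)=0$.
\item If $U$ is a sum of representations $\tau^+$ with $\tau\in\Pi_{\xi\oplus\one}$ and $\tau(-1)=1$, then
\[
\lim_{s\to0}\gamma(s,\xi)R_U(s)=2\cdot\mathrm{id}_U.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
In case (1), $M(s)$ is holomorphic at $0$ by Theorem~\ref{arthur-lir}. By Lemma~\ref{M-R}, $R_U(s)v$ is then $1-q^{-2s}$ times a function holomorphic at $0$.

In case (2), Theorem~\ref{arthur-lir} gives
\[
\gamma(s,\xi)\gamma(s,\one)M(s)\Phi_{s,v}(1)\longrightarrow\Phi_{0,v}(1)=v.
\]
Tate's functional equation for the characteristic function of $\cO$ gives
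\[
\gamma(s,\one)\frac{\vol(\cO^\times)}{1-q^{-s}}\longrightarrow1,\qquad\text{and so}\qquad\gamma(s,\one)\frac{\vol(\cO^\times)}{1-q^{-2s}}\longrightarrow\frac12.
\]
Now apply Lemma~\ref{M-R}.
\end{proof}

\begin{lemma}\label{discrete}
If $U$ is square-integrable, then \eqref{R} converges at $s=0$.
\end{lemma}

\begin{proof}
Since $\Lambda$ is self-dual, $N$ is a submersion on $\{\|x\|=1\}$. The set where $h=q^k$ therefore has volume $O(q^{-k}\cdot q^{4k})$. On this set $r_x-1$ has rank one and norm $q^k$, so the elementary divisors of $r_x$ have absolute values $q^k,1,\dots,1,q^{-k}$. Harish-Chandra's function $\Xi$ is $O(q^{-3k}(1+k)^d)$ there, for some $d$. The matrix coefficients of $U$ are Schwartz functions \cite[\S III]{Wa}, so the sum over $k$ converges.
\end{proof}

\section{Character formulas}\label{formulas}

Fix a tempered parameter $\xi$ for $\Sp_6$.

\subsection{The representation $W$}

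Let $\cP$ be the set of all $\tau^+$ with $\tau\in\Pi_{\xi\oplus\one}$ and $\tau(-1)=1$. We view these as representations of $\tO_{(1)}$ and put
\[
W=\Ind_{\tO_{(1)}}^{D_1}\Big(\bigoplus_{\tau^+\in\cP}\tau^+\Big).
\]
This is a unitary representation of finite length, possibly zero.

\begin{lemma}\label{W}
The representation $W$ has the following properties.
\begin{enumerate}
\item Its restriction to $\tO_{(1)}$ is a sum of members of $\cP$.
\item Its character vanishes outside $\tO_{(1)}$. For strongly regular $A\in\tO_8^-$,
\[
\Theta_W(A)=\frac m2\big(\STh_\xi(A)+\STh_\xi(-A)\big).
\]
\item Its restriction to $D$ is a sum of irreducible tempered representations $\Pi$ with $\phi_1(\Pi)=\xi\oplus\one$. If $\xi=\varphi_7$, then each member of $\Pi^\sharp_\varphi$ occurs exactly $n_\varphi$ times.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{arthur-twisted}, the sum of the characters of the members of $\cP$ equals $\frac12(\STh_\xi(A)+\STh_\xi(-A))$ on $\tO_8^-$. This function depends only on the characteristic polynomial, so it is invariant under conjugation by $D_1$. Twisted characters of non-isomorphic irreducible representations of $\SO_8$ are linearly independent, and the two extensions of one representation have opposite characters on $\tO_8^-$. Hence $D_1$ permutes $\cP$. Parts (1) and (2) follow, because $\tO_{(1)}$ is normal of index $m$.

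The restriction of $W$ to $D$ is induced from the representation $\bigoplus\tau$ of $\SO_{(1)}$. Part (3) follows from Frobenius reciprocity and Lemma~\ref{xu}.
\end{proof}

\begin{lemma}\label{split}
There is a decomposition $W=W'\oplus W''$ under $D_1$ such that:
\begin{enumerate}
\item for every constituent $\Pi$ of $W''|_D$, the parameter $\phi_3(\Pi)$ does not contain $\one$;
\item $W'=0$ if $\xi$ does not factor through $G_2(\C)$;
\item if $\xi=\varphi_7$, then $W'$ extends to a representation $\widetilde W$ of $D^+$ whose restriction to $\tO_{(3)}$ is a sum of members of $\cP$, and whose character on $D\theta$ is $n_\varphi\,\STh_\varphi\circ\cN$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W'$ be the sum of the isotypic components of $W|_D$ for which $\one$ occurs in $\phi_3(\Pi)$. Let $W''$ be the sum of the others. A constituent $\Pi$ of $W'$ also has $\one$ in $\phi_1(\Pi)=\xi\oplus\one$. By Theorem~\ref{takanashi}, it lies in a packet $\Pi^\sharp_\varphi$ with $\varphi_7=\xi$, and it is invariant under $D^+$. So $W'$ and its orthogonal complement $W''$ are stable under $D_1$. This proves (1) and (2).

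Suppose $\xi=\varphi_7$. By Lemma~\ref{W}(3), $W'|_D$ consists of $n_\varphi$ copies of each member of $\Pi^\sharp_\varphi$. Each irreducible $D_1$-summand of $W'$ is one of the two extensions of such a member to $D_1$, so it extends to $D^+$. Let $\widetilde W$ be the sum of these extensions. Theorem~\ref{takanashi}(3) gives its character on $D\theta$. The operator $\widetilde W(\theta)$ identifies its restrictions to $\tO_{(3)}$ and $\tO_{(1)}$ as representations of $\tO_8$, so Lemma~\ref{W}(1) completes the proof.
\end{proof}

\subsection{The stable character of $G_2$}

\begin{definition}
For $f\in C_c^\infty(\Spin_8)$, let
\[
Z(s,f,\xi)=\int_\Sph\|x\|^{-2s}\Big(\int_{\Spin_8}f(g)\,\STh_\xi(A_{g,x})\,dg\Big)dx.
\]
\end{definition}

The inner integral converges absolutely. Indeed, $g\mapsto A_{g,x}$ is a local isomorphism from $\Spin_8$ to $\tO_8^-$, and $\STh_\xi$ is locally integrable there by Theorem~\ref{arthur-twisted}.

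The factors $\sigma_x$ and $\theta g$ do not act on $W$ separately. We therefore use the involution $\sigma_1$ attached to $1\in\Oc$ and write
\[
\sigma_x\theta g=(\sigma_x\sigma_1)(\sigma_1\theta g),\qquad\sigma_x\sigma_1\in D,\quad\sigma_1\theta g\in D_1.
\]
Put $T_f=\int f(g)\,W(\sigma_1\theta g)\,dg$. This operator lies in $W\otimes W^\vee$, and it preserves $W'$ and $W''$. Put also
\[
B(s)=\int_\PP h([x])^{-s}\,W(\sigma_x\sigma_1)\,d[x].
\]
The operator $B(s)$ depends only on $W|_D$. On an irreducible summand $\Pi$ it is given by
\begin{equation}\label{B-R}
B(s)|_\Pi=\big(R_U(s)\,U(\sigma_1)\big)\big|_\Pi,\qquad U=\big(\Ind_D^{D_3}\Pi\big)\big|_{\tO_{(3)}}.
\end{equation}
Here $U$ has parameter $\phi_3(\Pi)$. By Lemma~\ref{M-R}, $B(s)$ converges for $\operatorname{Re}s>0$ and is rational in $q^{-s}$.

\begin{proposition}\label{trace}
For $\operatorname{Re}s>0$, the outer integral in $Z(s,f,\xi)$ converges absolutely, and
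\[
\tr\big(B(s)T_f\big)=2\,Z(s,f,\xi).
\]
\end{proposition}

\begin{proof}
The function $[x]\mapsto\tr(W(\sigma_x\sigma_1)T_f)$ is a finite sum of matrix coefficients. Hence
\[
\tr\big(B(s)T_f\big)=\int_\PP h([x])^{-s}\Big(\int_{\Spin_8}f(g)\,\Theta_W(\sigma_x\theta g)\,dg\Big)d[x],
\]
and the outer integral converges absolutely. By Lemmas~\ref{sigma} and~\ref{W}(2), the inner integral vanishes unless $N(x)$ is a square. For $x\in\Sph$ we have $h([x])=\|x\|^2$ and $A_{g,-x}=-A_{g,x}$, so
\[
\Theta_W(\sigma_x\theta g)=\frac m2\big(\STh_\xi(A_{g,x})+\STh_\xi(A_{g,-x})\big).
\]
Lemma~\ref{measure} now shows that $\tr(B(s)T_f)$ is $m|2|/2$ times the integral over $\Sph$ of the even part of the integrand of $Z(s,f,\xi)$. By \eqref{index}, $m|2|/2=2$.

The odd part of the integrand comes from the $\tau$ with $\tau(-1)=-1$. We check that it is integrable, so that its integral is zero. It is a finite sum of tempered matrix coefficients of $\tO_8$, evaluated at $A_{1,x}$ and multiplied by $\|x\|^{-2s}$. For $x\in\Sph$, the class of $A_{1,x}$ in $D^+$ is $\sigma_x\theta$. Since $\Xi$ is a function on the adjoint group, $\Xi(A_{1,x})$ is comparable to $\Xi(r_x)$. The estimates in the proof of Lemma~\ref{discrete} then give convergence for $\operatorname{Re}s>0$.
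\end{proof}

\begin{theorem}\label{main}
Let $\xi$ be a tempered parameter for $\Sp_6$, and let $f\in C_c^\infty(\Spin_8)$. Then $Z(s,f,\xi)$ is rational in $q^{-s}$, and
\[
\lim_{s\to0}\gamma(s,\xi)\,Z(s,f,\xi)=
\begin{cases}
\displaystyle n_\varphi\int_{\Spin_8}f(g)\,\STh_\varphi(\cN g)\,dg&\text{if }\xi=\varphi_7,\\[3mm]
0&\text{if $\xi$ does not factor through $G_2(\C)$.}
\end{cases}
\]
If $\xi$ is discrete and does not contain $\one$, then $Z(s,f,\xi)$ converges at $s=0$, and the limit is $\gamma(0,\xi)Z(0,f,\xi)$.
\end{theorem}

\begin{proof}
By Proposition~\ref{trace},
\[
2\gamma(s,\xi)Z(s,f,\xi)=\tr\big(\gamma(s,\xi)B(s)T_f\mid W'\big)+\tr\big(\gamma(s,\xi)B(s)T_f\mid W''\big).
\]
This is rational in $q^{-s}$. Since $T_f$ has finite rank, we may take limits inside the traces.

On $W''$ we have $B(s)\to0$, by \eqref{B-R}, Lemma~\ref{split}(1) and Proposition~\ref{limit}(1). As $\gamma(s,\xi)$ is holomorphic at $0$, the second trace tends to $0$. If $\xi$ does not factor through $G_2(\C)$, then $W'=0$ and we are done.

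Suppose $\xi=\varphi_7$. On $W'$ we have
\[
B(s)T_f=R_U(s)\int_{\Spin_8}f(g)\,\widetilde W(\theta g)\,dg,\qquad U=\widetilde W|_{\tO_{(3)}}.
\]
By Lemma~\ref{split}(3) and Proposition~\ref{limit}(2), $\gamma(s,\xi)R_U(s)\to2$. So the first trace tends to
\[
2\int f(g)\,\Theta_{\widetilde W}(\theta g)\,dg=2n_\varphi\int f(g)\,\STh_\varphi(\cN g)\,dg.
\]

Finally, if $\xi$ is discrete and does not contain $\one$, then every $\tau\in\Pi_{\xi\oplus\one}$ is square-integrable. The estimates of Lemma~\ref{discrete} then apply at $s=0$, and dominated convergence gives the last assertion.
\end{proof}

\begin{remark}\label{pointwise}
By Lemma~\ref{norm-formula}, every strongly regular stable class of $G_2$ is $\cN g_0$ for some $g_0\in\Spin_8$. The function $\STh_\varphi\circ\cN$ is constant near $g_0$. Taking $f$ to be the normalized characteristic function of a small neighborhood of $g_0$ gives the value of $\STh_\varphi$ on that class. In particular, the limit in Theorem~\ref{main} is nonzero for some $f$ if and only if $\xi$ factors through $G_2(\C)$.
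\end{remark}

\begin{remark}
The constant can be checked directly when $\psi$ is unramified and $\varphi$ is unramified and in general position. Write $\varphi_7=\varphi_6\oplus\one$, and let $f$ be the unit of the spherical Hecke algebra. The inner integral in $Z$ is then a zonal spherical function of $\SO_8$. Put $c=(1+q^{-1}+q^{-2}+q^{-3})(1+q^{-3})$. For $k\geq1$, the shell $\|x\|=q^k$ in $\Sph$ has volume $(1-q^{-1})c\,q^{6k}$. On this shell, Macdonald's formula is a sum of eight terms, indexed by the weights of a half-spin representation. Exactly two of them do not oscillate with $k$, and each of these equals $c^{-1}q^{-6k}\gamma(0,\varphi_6)^{-1}$. Hence
\[
\lim_{s\to0}\gamma(s,\varphi_7)Z(s,f,\varphi_7)=\lim_{s\to0}\frac{1-q^{-s}}{1-q^{s-1}}\cdot\frac{2(1-q^{-1})}{1-q^{-2s}}=1.
\]
This agrees with Theorem~\ref{main}, since $n_\varphi=1$ and $\theta$ fixes the spherical vector.
\end{remark}

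\subsection{The inverse formula}

We identify $A\in\tO_8^-$ with its class in $\tO_{(1)}$. Then $\sigma_xA\in D\theta$ for all $[x]\in\PP$.

\begin{theorem}\label{inverse}
Let $\varphi$ be a tempered parameter for $G_2$, and let $f\in C_c^\infty(\tO_8^-)$. Then
\[
\int f(A)\,\STh_{\varphi_7}(A)\,dA=\frac12\lim_{s\to0}\gamma(s,\varphi_7)\int_\PP h([x])^{-s}\Big(\int f(A)\,\STh_\varphi\big(\cN(\sigma_xA)\big)\,dA\Big)d[x].
\]
The integral over $\PP$ converges for $\operatorname{Re}s>0$.
\end{theorem}

\begin{proof}
Take $\xi=\varphi_7$. For each $\Pi\in\Pi^\sharp_\varphi$, choose a summand of $\widetilde W$ that extends $\Pi$. Let $X$ be the sum of the chosen summands. By Lemmas~\ref{xu} and~\ref{W}(1), the restriction of $X$ to $\tO_{(1)}$ is the sum of the $\tau^+$ over all $\tau\in\Pi_{\varphi_7\oplus\one}$, each taken once. The same holds for $U=X|_{\tO_{(3)}}$.

By Theorem~\ref{arthur-twisted}, the left side is $\tr X(f)$. By Theorem~\ref{takanashi}(3), the integral over $\PP$ is $\tr(R_U(s)X(f))$. The result follows from Lemma~\ref{M-R} and Proposition~\ref{limit}(2).
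\end{proof}

\subsection{Characterizing the correspondence}

For $1\ne a\in S_\varphi$, let $\Theta_\varphi^a$ be the endoscopic transfer to $G_2$ of the stable character of $\SO_4$ or $\PGL_3$ attached to $(\varphi,a)$. Its value at a regular element is a finite sum of character values of $\GL_2\times\GL_2$ or $\GL_3$, weighted by transfer factors.

Let $\Theta^1_\varphi$ be the function on strongly regular stable classes of $G_2$ whose pullback by $\cN$ represents the distribution
\[
f\longmapsto n_\varphi^{-1}\lim_{s\to0}\gamma(s,\varphi_7)Z(s,f,\varphi_7).
\]
All the functions $\Theta^a_\varphi$ are obtained from $\varphi$ using only the Local Langlands Correspondence for general linear groups.

\begin{corollary}\label{characterization}
Let $\varphi$ be a tempered parameter for $G_2$. Its Gan--Savin packet is the set of irreducible representations whose characters occur in $\Theta^1_\varphi$. For every irreducible representation $\rho$ of $S_\varphi$,
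\[
\Theta_{\pi(\varphi,\rho)}=\frac1{|S_\varphi|}\sum_{a\in S_\varphi}\overline{\tr\rho(a)}\ \Theta^a_\varphi.
\]
Thus $(\varphi,\rho)\mapsto\pi(\varphi,\rho)$ is the only assignment for which $\sum_\rho\tr\rho(a)\,\Theta_{\pi(\varphi,\rho)}=\Theta^a_\varphi$ for all $a\in S_\varphi$.
\end{corollary}

\begin{proof}
The identity for $a=1$ is Theorem~\ref{main} together with Remark~\ref{pointwise}. The identities for $a\ne1$ are the endoscopic character identities of \cite{Ta2}. Apply the orthogonality relations for $S_\varphi$ and the linear independence of characters.
\end{proof}

\begin{remark}
We write out the formula for the parameters considered in \cite{SX}. Let $\psi$ be unramified, and let $\nu_3$ be the irreducible $3$-dimensional representation of $\SL_2(\C)$.

For a tamely ramified quadratic character $\eta$, we have $\varphi_7=\nu_3\oplus\eta\nu_3\oplus\eta$ and $n_\varphi=2$. Moreover $\gamma(0,\nu_3)=q^2/(q+1)$ and $\gamma(0,\eta\nu_3\oplus\eta)=q^2$. So the sum of the two characters in the packet is
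\[
\STh_\varphi(\cN g)=\frac{q^4}{2(q+1)}\int_\Sph\STh_{\varphi_7}(A_{g,x})\,dx.
\]

For a tamely ramified cubic character $\eta$, we have $\varphi_7=\eta\nu_3\oplus\eta^{-1}\nu_3\oplus\one$ and $n_\varphi=1$. The sum of the three characters is
\[
\STh_\varphi(\cN g)=\frac{q^4}{q-1}\lim_{s\to0}(1-q^{-s})\int_\Sph\STh_{\varphi_7}(A_{g,x})\,\|x\|^{-2s}dx.
\]
Here $\STh_{\varphi_7}$ is the character induced from the twisted Steinberg representation of the Levi subgroup $\GL_3\subset\Sp_6$. Both identities hold as distributions in $g$.
\end{remark}

\appendix

\section{Norms of twisted conjugacy classes}\label{norms}

\subsection{Transfer identities as identities of functions}

Let $\vartheta$ be the pinned automorphism of order $2$ of $\SO_8$, or a pinned automorphism of order $3$ of $\PGSO_8$. Let $T$ be the torus of the pinning. The principal twisted endoscopic group $H$ is $\Sp_6$ in the first case and $G_2$ in the second. Its maximal torus is $T/(1-\vartheta)T$, and its roots are the sums $N\alpha$ over the $\vartheta$-orbits of roots $\alpha$. The norm of $t\vartheta$ is the image of $t$ \cite[\S\S1, 3]{KS}.

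No $\vartheta$-orbit contains two roots whose sum is a root, and the endoscopic element is $1$. Hence the Whittaker-normalized transfer factor, without its discriminant term, is identically $1$ on related pairs \cite[\S\S4--5]{KS}. Also
\[
\det\big(1-\Ad(t\vartheta)\mid\mathfrak{so}_8/\mathfrak t\big)=\prod_{\text{orbits}}\big(1-N\alpha(t)\big),
\]
which is the Weyl discriminant of the norm. Let $\STh$ be a stable character of $H$. By the twisted Weyl integration formula, the distribution $f\mapsto\STh(f^H)$ is represented by the pullback of $\STh$ under the norm map. This is the form in which we stated Theorems~\ref{arthur-twisted} and~\ref{takanashi}(3).

In the case of order $2$, let $t$ have eigenvalues $t_1^{\pm1},\dots,t_4^{\pm1}$. Then $tr_0$ has eigenvalues $t_1^{\pm1},t_2^{\pm1},t_3^{\pm1},1,-1$. So the norm of $A\in\tO_8^-$ has characteristic polynomial $P_A$.

\subsection{Calculating the norm for triality}

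Let $\chi_7$ and $\chi_{14}$ be the characters of the fundamental representations of $G_2$. They are coordinates on the set of semisimple stable classes.

\begin{lemma}\label{norm-formula}
For $g\in\Spin_8$ with $\theta g$ strongly regular,
\[
\chi_7(\cN g)=\tr\big(\Ad(\theta g)\mid\mathfrak{so}_8\big),\qquad\chi_{14}(\cN g)=\chi_7(\cN g)+\tr(g_3g_2g_1\mid\Oc)-1.
\]
Every strongly regular stable class of $G_2(F)$ is of the form $\cN g$.
\end{lemma}

\begin{proof}
Over $\overline F$ we may assume that $\theta g=t\theta$, with $t$ in a maximal torus of $\Spin_8^\theta$. The short roots of $H$ are the six roots fixed by $\theta$. Its long roots are the sums over the six orbits of size $3$.

The operator $\Ad(t\theta)$ has trace $1$ on $\mathfrak t$. It acts by $\alpha(t)$ on the root space of a fixed root $\alpha$, and it permutes the other root spaces without fixing any of them. This gives the first formula.

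The element $(\theta g)^3$ acts on $V_1$ by $g_3g_2g_1$. The eigenvalues of $(t\theta)^3=t^3$ on $V_1$ are $1$, $1$, and the six numbers $\alpha(t)^3=N\alpha(t)$ for the orbits of size $3$. So $\tr(g_3g_2g_1)$ is $2$ plus the sum of the values of the long roots of $H$. This gives the second formula.

The center of $\Spin_8$ has no $\theta$-invariants or coinvariants, so the geometric quotient of $\Spin_8\theta$ by conjugation is the space of semisimple classes of $H$. Since $\Spin_8$ is simply connected, the quotient map has a twisted Steinberg cross-section \cite{Mo}. This section is built from the pinning, so it is defined over $F$. This proves the last assertion.
\end{proof}

\end{document}
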